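\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
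\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Instability of typical steady flows]{Spectral instability of
typical three-dimensional steady flows at all small viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Navier--Stokes equations on the three-torus are linearized at a
smooth steady flow, with no assumption of symmetry or integrability.
For almost every flow, in the sense of prevalence, a short-wave
instability along an elliptic closed streamline is shown to produce at
least $\e^{-1/2+o(1)}$ unstable eigenvalues at every sufficiently small
viscosity $\e$. Their growth rates are asymptotically no smaller than
the rate given by geometric optics. Flows with such a streamline form a
$C^1$-open and $C^1$-dense set. The conclusion also holds for almost
every viscous correction of any given steady Euler flow in this set.
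\end{abstract}

\maketitle

\section{Introduction}

A fluid of viscosity $\e$ in the periodic box $\T^3=(\R/2\pi\Z)^3$
obeys the Navier--Stokes equations
\begin{equation}\label{NS}
\p_tq=-(q\cdot\nabla)q-\nabla\varpi+\e\Delta q+F_\e,\qquad \dv q=0 .
\end{equation}
Every smooth divergence-free field $u$ is an equilibrium of \eqref{NS}
for a suitable force. The force can be taken to vanish with $\e$
exactly when $u$ is a steady Euler flow. A small disturbance of $u$
satisfies
\begin{equation}\label{LNS}
\p_tv=-(u\cdot\nabla)v-(v\cdot\nabla)u-\nabla\varpi+\e\Delta v,
\qquad \dv v=0 .
\end{equation}
One expects a three-dimensional flow with no special structure to be
unstable at all large Reynolds numbers. The aim of this paper is to
prove a statement of this kind.

For $\e=0$ there is a general theory, based on geometric optics. After
Bayly's work on elliptical and centrifugal instabilities
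\cite{B86,B88}, Friedlander and Vishik \cite{FV} and Lifschitz and
Hameiri \cite{LH} reduced the growth of short waves to a system of ODEs
along streamlines. Vishik \cite{V} showed that the maximal exponent
$\mu$ of this system determines the essential spectral radius of the
Euler evolution. See \cite{D} for a recent application.

Much less is known for $\e>0$. Inviscid instability is necessary for a
viscous growth rate that stays positive as $\e\to0$ \cite{VF}. In the
other direction, Shvydkoy and Friedlander \cite{SF} proved that Euler
eigenvalues with $\re\lambda>\mu$ are limits of Navier--Stokes
eigenvalues. Their theorem leaves open what becomes of the short-wave
instabilities themselves, and it requires an Euler eigenvalue as input.
To our knowledge, unstable eigenvalues at zero or small viscosity have
been found only for flows with a continuous symmetry and for their
perturbations. Examples are parallel flows \cite{MS,CDMV}, planar cells
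\cite{CCDV}, vortex rings \cite{ABC} and vortex columns. For the
columns, Albritton and O\.za\'nski \cite{AO} constructed inviscid
short-wave eigenmodes by separation of variables. For the related
dynamo equation, an open set of flows that are unstable at all small
diffusivities was recently constructed in \cite{CSV} from a particular
stretch-fold-shear mechanism.

We show that, typically, one closed streamline suffices. Suppose that
the streamline is elliptic and that short waves grow along it at a rate
$\beta>0$. Then, outside a negligible set of flows, \eqref{LNS} has
many eigenvalues with $\re\lambda\geq\beta-o(1)$ for \emph{all} small
$\e$. Nothing is assumed about the rest of the flow, which may be
chaotic and may have stagnation points. We also show that the
hypothesis holds on a $C^1$-open and $C^1$-dense set of flows.

Wave packets alone do not give such a result. They are only approximate
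eigenfunctions of an operator that is far from normal. The pressure
couples them to the rest of the flow, where errors may grow faster than
the packets do. We use instead the trace of the semigroup at times
$K\log(1/\e)$, with $K$ large. Traces are expressed through closed
orbits by Guillemin's formula \cite{Gu}, and they are a known source of
spectral lower bounds in hyperbolic dynamics \cite{JZ}; see also
\cite{Go} for traces of randomly perturbed transfer operators. For a
general flow we cannot compute the trace at such long times. However,
its \emph{derivative} with respect to a change of $u$ near the
streamline can be computed, because the rest of the flow drops out of
it. The unknown part of the trace is holomorphic in $\e$. It is
therefore close to a polynomial of degree $O(\log(1/\e))$, and such a
polynomial can cancel the known part only for a small set of flows.

The results are stated in Section~\ref{S:results}. The derivative of
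the trace is computed in Section~\ref{S:trace}, and the spectral
theorems are deduced in Section~\ref{S:proof}. Section~\ref{S:dense}
proves the density statement. Two auxiliary facts are collected in the
appendix.

\section{Formulation of the results}\label{S:results}

Let $\cX$ be the Fr\'echet space of real, smooth, divergence-free
fields on $\T^3$. Let $\bQ=\nabla\Delta^{-1}\dv$ be the orthogonal
projection onto gradients. For $u\in\cX$ we consider on
$L^2=L^2(\T^3;\C^3)$ the operator
\begin{equation}\label{L}
\bL^\e_uv=-(u\cdot\nabla)v+(2\bQ-I)(\p u\,v)+\e\Delta v .
\end{equation}
Note that $\bL^0_u$ is linear in $u$. On divergence-free fields
\eqref{L} is the right hand side of \eqref{LNS}. In general
$\dv\bL_u^\e v=(-u\cdot\nabla+\e\Delta)\dv v$, and the scalar operator
here is dissipative. So generalized eigenfunctions with $\re\lambda>0$
are divergence-free, and \eqref{L} and \eqref{LNS} have the same
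unstable spectrum. For $\sigma,\e>0$ we denote by $\cN_\sigma(u,\e)$
the number of eigenvalues with $\re\lambda>\sigma$, counted with
algebraic multiplicity.

Let $\f_t$ be the flow of $u$. Short waves are governed by the system
\begin{equation}\label{BAS}
\dot x=u(x),\qquad \dot\xi=-\p u^\top\xi,\qquad \dot b=a_u(x,\xi)\,b,
\end{equation}
where
\[
a_u(x,\xi)=\Big(2\frac{\xi\otimes\xi}{|\xi|^2}-I\Big)\p u(x).
\]
The quantities $u\cdot\xi$ and $b\cdot\xi$ are conserved.

A closed streamline is a nonconstant periodic solution $\g(t)$ of
$\dot x=u(x)$. Let $T$ be its minimal period. The streamline is
\emph{elliptic} if $\p\f_T(\g(0))$ has two non-real eigenvalues. In
that case the second equation in \eqref{BAS} has a unique $T$-periodic
solution $\xi_\g$ with $u\cdot\xi_\g=1$. The family of planes
$\Pi_t=\xi_\g(t)^\perp$ is invariant both under $\p\f_t$ and under the
equation for $b$. Let $P$ and $B$ be the respective period maps on
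$\Pi_0$. Both have determinant one, since $\tr\p u=0$ and
$\tr a_u=-\frac{d}{dt}\log|\xi|^2$.

\begin{definition}
An elliptic closed streamline is \emph{active} if $|\tr B|>2$. Its
exponent $\beta(\g)>0$ is $T^{-1}$ times the logarithm of the spectral
radius of $B$. We denote by $\cU$ the set of $u\in\cX$ that have an
active streamline. We put $\beta(u)=\sup_\g\beta(\g)$ for $u\in\cU$,
and $\beta(u)=0$ otherwise.
\end{definition}

Thus activity is the classical short-wave criterion for a periodic wave
vector, and $\beta(u)\leq\mu$.

The words ``almost every'' are understood in the sense of prevalence
\cite{HSY}. A Borel subset of $\cX$ is \emph{shy} if some compactly
supported probability measure vanishes on all its translates. A
property holds for almost every field if it holds outside a shy set.
Countable unions of shy sets are shy, and the complement of a shy set
is dense.

\begin{theorem}\label{T:main}
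Almost every $u\in\cX$ has the following property. If
$0<\sigma<\beta(u)$ and $\delta>0$, then
\[
\cN_\sigma(u,\e)\geq\e^{-1/2+\delta}\qquad
\text{for all sufficiently small }\e>0 .
\]
\end{theorem}

This theorem says nothing about a prescribed $u$, such as a steady
Euler flow. The next one does. It concerns equilibria that depend
smoothly on the viscosity, as is allowed in \cite{SF}. If $u$ is a
steady Euler flow, their forces satisfy $F_\e=O(\e)$.

\begin{theorem}\label{T:given}
Let $u\in\cU$ be arbitrary and let $p\geq1$ be an integer. Almost every
$w\in\cX$ has the following property. If $0<\sigma<\beta(u)$ and
$\delta>0$, then
\[
\cN_\sigma(u+\e^pw,\e)\geq\e^{-1/2+\delta}\qquad
\text{for all sufficiently small }\e>0 .
\]
\end{theorem}

The last theorem shows how large the set $\cU$ is.

\begin{theorem}\label{T:dense}
\begin{enumerate}
\item[(i)] The $C^\infty$-closure of $\cU$ contains every field with an
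elliptic closed streamline, and every steady Euler flow whose Bernoulli
function is not constant.
\item[(ii)] The set $\cU$ is open and dense in $\cX$ for the $C^1$
topology.
\end{enumerate}
\end{theorem}

Together, Theorems~\ref{T:main} and \ref{T:dense} say that almost every
flow in a $C^1$-open and $C^1$-dense set is unstable at all large
Reynolds numbers, with a growth rate bounded away from zero.

\section{High frequency trace formula}\label{S:trace}

Fix a bounded set $\cB\subset\cX$ and numbers $M\geq1$, $\kappa>0$. Let
$\Lambda$ be a constant such that $|\p u|\leq\Lambda$ for all
$u\in\cB$. Then $\|e^{t\bL_u^\e}\|\leq e^{\Lambda t}$, because
$2\bQ-I$ is unitary. We call an active streamline \emph{$M$-regular} if
\begin{gather*}
M^{-1}\leq T\leq M,\qquad |\tr P|\leq2-M^{-1},\qquad
|\tr B|\geq2+M^{-1},\\
\dist(\g(t),\g(s))\geq M^{-1}\dist(t-s,T\Z)\quad\text{for all }t,s .
\end{gather*}
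These are closed conditions, and every active streamline satisfies them
for some $M$.

Let $\ell$ be a large parameter and let $\ell^{-4}\leq r\leq2\ell^{-4}$.
We make the following hypotheses.
\begin{enumerate}
\item[(H1)] $u\in\cB$ has an $M$-regular streamline $\g$, with exponent
$\beta$.
\item[(H2)] The integer $k$ and the time $t_0$ satisfy
$|kT-\ell|\leq M$, $\det(I-P^k)\geq1/(4M)$ and $|t_0-kT|\leq r$.
\item[(H3)] $w\in\cX$ is supported in the ball of radius $2r$ about
$\g(0)$, and $\|w\|_{C^j}\leq C_jr^{-j}$ for all $j$.
\item[(H4)] $\tau\geq e^{\kappa\ell}$ and $0<\e\leq\tau^{-2}$.
\end{enumerate}
An integer $k$ as in (H2) always exists. Indeed, if $e^{\pm i\omega}$
are the eigenvalues of $P$, then $\det(I-P^k)=4\sin^2(k\omega/2)$, and
$|\sin(\omega/2)|\leq|\sin(k\omega/2)|+|\sin((k+1)\omega/2)|$.

Constants $c,C$ may depend on $\cB$, $M$, $\kappa$, the $C_j$, and the
order of a derivative or of an expansion. We write $X\lesssim Y$, or
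$X=\tO(Y)$, if $|X|\leq C\ell^CY$. By (H4), a quantity that is
$\tO(\tau^{-N}e^{2\Lambda\ell})$ with $N$ large enough is
$\tO(\tau^{-1})$. We call such quantities negligible.

Fix $\rho\in C_0^\infty(\R)$, equal to $1$ near $0$ and supported in
$|t|\leq1/(2M)$. Define
\begin{equation}\label{G}
G(u,\e,\tau)=\int\rho(t-t_0)\,e^{i\tau t}\,\Tr e^{t\bL^\e_u}\,
\frac{dt}{t}.
\end{equation}
The traces exist by Lemma~\ref{L:semigroup}. Let $D_w$ denote the
derivative with respect to $u$ in the direction $w$, with $t_0$ fixed.
An elliptic streamline persists under perturbation. Pairing its
variational equation with $\xi_\g$ gives
\begin{equation}\label{DT}
D_wT=-\int_0^Tw(\g(s))\cdot\xi_\g(s)\,ds .
\end{equation}
We also put
\[
Z=\frac{1+\tr B^k}{k\det(I-P^k)}
\exp\Big\{-\e\tau^2k\int_0^T|\xi_\g|^2ds\Big\}.
\]
Apart from the viscous factor, $Ze^{i\tau kT}$ is the term that
Guillemin's formula assigns to $\g$. Finally, let $P_s,B_s$ be the
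period maps on $\Pi_s$, and let
\[
R_s=(1+\tr B^k)(I-P_s^k)^{-1}-B_s^k .
\]

\begin{theorem}\label{T:trace}
Under (H1)--(H4), for $\ell$ large,
\begin{equation}\label{first}
e^{-i\tau kT}D_wG=i\tau kZ\,D_wT+\tO(e^{\beta\ell}).
\end{equation}
Moreover, let $\nu=\max_\g(|w|+|\p w^\top\xi_\g|)$, and let $U(s)$ be
the restriction of $\p w(\g(s))$ to $\Pi_s$, followed by the orthogonal
projection onto $\Pi_s$. Then
\begin{equation}\label{second}
e^{-i\tau kT}D_wG=\frac{\int_0^T\tr(R_sU(s))\,ds}{\det(I-P^k)}
+\tO\big((\tau^{-1}+\tau\nu+\e\tau^2)e^{\beta\ell}\big).
\end{equation}
\end{theorem}

The proof occupies the remainder of this section. We write
$\bL=\bL_u^\e$ and use Euclidean coordinates centered at $\g(0)$. For
$|y|\leq\ell^{-2}$ and $|\xi|\geq1$ put
$\zeta=\p\f_t(y)^{-\top}\xi$. Let $\Psi(t,s)=\Psi(t,s;y,\xi)$ be the
propagator on $\C^3$ of the viscous amplitude equation
\begin{equation}\label{visc}
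\dot b=\big(a_u(\f_t(y),\zeta)-\e|\zeta|^2\big)b ,
\end{equation}
which also underlies the decomposition in \cite{SF}. Let $\Gamma$ be
the cone of vectors that make an angle at most $1/\ell$ with
$\xi_\g(0)$. Set $\Lambda(\xi)=\beta$ on $\Gamma$ and
$\Lambda(\xi)=\Lambda$ elsewhere, and
\[
E_t(\xi)=e^{\Lambda(\xi)t}\,(1+\e t|\xi|^2)^C\,e^{-c_*\e t|\xi|^2}.
\]
Here $c_*>0$ is a fixed small constant, while $C$ may change from one
estimate to another.

\begin{lemma}\label{L:flow}
For $|y|\leq\ell^{-2}$ and $0\leq s\leq t\leq2\ell$ we have
\begin{gather*}
\dist(\f_t(y),\g(t))\leq C|y|,\quad |(\p\f_t)^{\pm1}|\leq C,\quad
|\p^2\f_t|\leq C\ell,\quad |\p^\alpha\f_t|\lesssim1,\\
|\p_y^\alpha\p_\xi^{\alpha'}\Psi(t,s)|\lesssim
|\xi|^{-|\alpha'|}E_{t-s}(\xi).
\end{gather*}
\end{lemma}

\begin{proof}
The multipliers of the linearized flow along $\g$ are
$1,e^{\pm i\omega}$. They are uniformly separated, so this flow is
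bounded uniformly in time. Since $\ell|y|$ is small, variation of
constants and a continuity argument give the first bound. The
coefficients of the equation for $\p\f_t(y)$ then differ by
$O(\ell^{-2})$ from those along $\g$. Gronwall's inequality and
$\det\p\f_t=1$ give the second bound. Each higher derivative solves the
same linear equation, with a source that is polynomial in lower
derivatives. This gives the remaining bounds on $\f_t$. In particular
$c_*|\xi|^2\leq|\zeta|^2\leq C|\xi|^2$.

Let $\Psi_0$ be the propagator for $\e=0$. Always
$|\Psi_0(t,s)|\leq e^{\Lambda(t-s)}$. Along $(\g,\xi_\g)$ its
multipliers are the two eigenvalues of $B$ and the number $1$, since
$b\cdot\xi$ is conserved. So there $|\Psi_0(t,s)|\leq Ce^{\beta(t-s)}$.
For $\xi\in\Gamma$ the coefficients differ by $O(1/\ell)$ from those
along $(\g,\xi_\g)$, so the same bound holds. Derivatives of $\Psi_0$
are iterated integrals of products of propagators over consecutive time
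intervals, and therefore cost only powers of $\ell$. Finally,
$\Psi=\Psi_0\exp\{-\e\int_s^t|\zeta|^2\}$, and derivatives of the
exponential produce powers of $\e(t-s)|\xi|^2$.
\end{proof}

Let $\cS^m$ be the class of smooth $3\times3$ matrix functions
$b(t,y,\xi)$, defined for $0\leq t\leq2\ell$ and $|\xi|\geq1$, that
vanish for $y\notin\supp w$ and satisfy
\[
|\p_y^\alpha\p_\xi^{\alpha'}b|\lesssim|\xi|^{m-|\alpha'|}E_t(\xi).
\]
We denote by $[b]$ the function on $\T^3$ that equals
$e^{i\xi\cdot y}b(t,y,\xi)$ at $x=\f_t(y)$, extended by zero. Let
$\chi$ be a cutoff at scale $r$, equal to $1$ for $|x|\leq3r$ and
supported in $|x|\leq4r$. Operators act on matrices column by column.

\begin{lemma}\label{L:wkb}
For every $N\geq2$ there is $b\in\cS^1$ such that, for
$0\leq t\leq2\ell$,
\begin{equation}\label{wkb}
\big\|e^{t\bL}\bL_w^0(\chi e^{i\xi\cdot x}I)-[b]\big\|_{L^2}
\lesssim|\xi|^{2-N}e^{2\Lambda\ell}.
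\end{equation}
It has the form
\begin{equation}\label{form}
b=\Psi(t,0)\big(-i(w(y)\cdot\xi)I+a_w(y,\xi)\big)+b'+b'',
\end{equation}
where $b'\in\cS^0$, $b''\in\cS^{-1}$ and
$|b'|\lesssim|\xi|^{-1}(|w\cdot\xi|+|\p w^\top\xi|)E_t$. For $t\geq1$
the estimates defining these classes also hold for time derivatives.
\end{lemma}

\begin{proof}
Let $\nabla=\p\f_t^{-\top}\nabla_y$ denote differentiation in $x$. Then
\[
\Delta[h]=[(-|\zeta|^2+2i\zeta\cdot\nabla+i\dv\zeta+\Delta)h].
\]
Given $b\in\cS^m$, we solve $\Delta[h]=\dv[b]$ order by order in
$|\xi|$, dividing by $|\zeta|^2$ at each step. If $[h']$ is the error,
then $\bQ[b]-\nabla[h]=\pm\nabla\Delta^{-1}[h']$, and
$\nabla\Delta^{-1}$ is bounded on $L^2$. Hence
\begin{equation}\label{Q}
\big\|\bQ[b]-[(Q_0+\dots+Q_N)b]\big\|_{L^2}
\lesssim|\xi|^{m-N}e^{\Lambda t}.
\end{equation}
Here $Q_0=\zeta\otimes\zeta/|\zeta|^2$, and $Q_j$ is a differential
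operator in $y$ of order at most $j$. Its coefficients are homogeneous
of degree $-j$ in $\xi$, with all derivatives $\tO(1)$ on $|\xi|=1$.

At $t=0$ this gives $\bL_w^0(\chi e^{i\xi\cdot x}I)=[g]+\tO(|\xi|^{-N})$
in $L^2$, where $g$ equals $-i(w\cdot\xi)I+a_w$ up to a term of order
$-1$. Next, $(\p_t+u\cdot\nabla)[b]=[\p_tb]$. So, up to the remainder
in \eqref{Q},
\[
(\p_t-\bL)[b]=[(\p_t-a_u+\e|\zeta|^2-H_1-H_2)b],
\]
where
\[
H_1=\e(2i\zeta\cdot\nabla+i\dv\zeta)+2Q_1\p u,\qquad
H_2=\e\Delta+2(Q_2+\dots+Q_N)\p u .
\]
The operator $H_j$ maps $\cS^m$ into $\cS^{m-j}+\e|\xi|^2\cS^{m-j}$. By
Lemma~\ref{L:flow}, the operator
$\mathcal Jf=\int_0^t\Psi(t,s)f(s)\,ds$ maps the latter class into
$\cS^{m-j}$, since the factor $\e t|\xi|^2$ is absorbed by $E_t$. Put
\[
b_0=\Psi(t,0)g,\qquad b_{j+1}=\mathcal J(H_1+H_2)b_j,\qquad
b=b_0+\dots+b_N .
\]
Then $b_j\in\cS^{1-j}$ and
$\|(\p_t-\bL)[b]\|_{L^2}\lesssim|\xi|^{2-N}e^{\Lambda t}$. Duhamel's
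formula gives \eqref{wkb}.

Formula \eqref{form} holds with
$b'=-i\mathcal JH_1((w\cdot\xi)\Psi(\cdot,0))$. The pointwise bound on
$b'$ follows because $H_1$ has order one and $\mathcal J$ acts at fixed
$y$. Time derivatives are found from the equations for the $b_j$. They
cost powers of $1+\e|\xi|^2$, which are absorbed by $E_t$ when
$t\geq1$.
\end{proof}

Note that the flow away from $\g$ has entered only through the bound
$\|e^{t\bL}\|\leq e^{\Lambda t}$. We now turn to the trace. By
Lemma~\ref{L:semigroup},
\[
D_wG=\int\rho(t-t_0)e^{i\tau t}\Tr(e^{t\bL}\bL^0_w)\,dt .
\]
Since $\bL_w^0=\bL^0_w\chi^2$, the last trace equals that of
$\chi e^{t\bL}\bL_w^0\chi$. This operator has a smooth kernel supported
in one coordinate chart. By Fourier inversion its trace is
\[
(2\pi)^{-3}\iint\chi(x)e^{-i\xi\cdot x}
\tr\big(e^{t\bL}f_\xi\big)(x)\,dx\,d\xi,\qquad
f_\xi=\bL_w^0(\chi e^{i\xi\cdot x}I).
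\]
We split the $\xi$-integral with $\psi=\psi_0(\tau^{-1/4}\xi)$, where
$\psi_0$ is smooth, equals $1$ for $|\xi|\leq1$ and vanishes for
$|\xi|\geq2$.

On the support of $\psi$ we have
$\|\bL^jf_\xi\|_{L^2}\lesssim\tau^{(2j+1)/4}$. We integrate by parts
$N$ times in $t$, using $\p_t^je^{t\bL}f_\xi=e^{t\bL}\bL^jf_\xi$. The
low frequencies then contribute $\tO(\tau^{1-N/2}e^{2\Lambda\ell})$,
which is negligible. On the support of $1-\psi$ the error in
\eqref{wkb} is negligible after integration in $\xi$, if $N$ is large.
Substituting $x=\f_t(y)$, we are left with
\begin{equation}\label{osc}
(2\pi)^{-3}\iiint e^{i\tau t+i\xi\cdot(y-\f_t(y))}\rho(t-t_0)\,
\chi(\f_t(y))\,(1-\psi)\tr b\;dy\,dt\,d\xi .
\end{equation}

On the support of the integrand $|y|\leq2r$ and $|\f_t(y)|\leq4r$.
Hence $\g(t)$ is within $Cr$ of $\g(0)$. By $M$-regularity
$|t-kT|\leq Cr$, so $\rho(t-t_0)=1$ there. Write $y=\g(s)+z$ with
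$z\in\Pi_s$ and $|s|,|z|\leq Cr$. For fixed $s$ we replace $(t,z)$ by
the variable $Y=y-\f_t(y)$. At $(kT,0)$ we have $Y=0$ and
\begin{equation}\label{dY}
dY=-u\,dt+(I-P_s^k)\,dz .
\end{equation}
By (H2) this differential has a bounded inverse, and the second
derivatives are $O(\ell)$. So the change of variables is valid on a
ball of radius $c\ell^{-2}\gg r$, and all derivatives of its inverse
are $\tO(1)$. We get $dy\,dt=J\,ds\,dY$, with $J=1/\det(I-P^k)$ at
$Y=0$. Pairing \eqref{dY} with $\xi_\g(s)$ and using Taylor's formula,
we can write
\[
t=kT-Y\cdot\xi_*(Y),\qquad \xi_*(0)=\xi_\g(s),
\]
with $|\xi_*-\xi_\g(0)|\leq C\ell r$ on the support. The substitution
$\xi=\tau(\xi_*(Y)+\eta)$ turns \eqref{osc} into
\begin{equation}\label{quad}
e^{i\tau kT}\int ds\,\Big(\frac{\tau}{2\pi}\Big)^3
\iint e^{i\tau\eta\cdot Y}f(s,Y,\eta)\,dY\,d\eta,
\end{equation}
where $f=J\,\chi(\f_t(y))\,(1-\psi)\tr b$.

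We insert a cutoff in $\eta$ at scale $\ell^{-2}$. Where
$|\eta|\geq\ell^{-2}/2$ we integrate by parts in $Y$. Since
$|\xi|\geq\tau^{1/4}$, each derivative of $f$ costs at most
$\tO(\tau^{3/4})$, while we gain $(\tau|\eta|)^{-1}$. So this region is
negligible. Where $|\eta|\leq\ell^{-2}$ we have $\xi\in\Gamma$ and
$c\tau\leq|\xi|\leq C\tau$. There a term of class $\cS^m$ in $b$
contributes $\tO(\tau^me^{\beta\ell})$ to $f$ and to all its
derivatives. The stationary phase expansion for the phase $\eta\cdot Y$
shows that the integrand of the $s$-integral in \eqref{quad} is
\begin{equation}\label{sp}
f(s,0,0)+\frac i\tau\sum_j\p_{Y_j}\p_{\eta_j}f(s,0,0)
+\tO(\tau^{-1}e^{\beta\ell}).
\end{equation}

At $Y=\eta=0$ we have $t=kT$, $y=\g(s)$ and $\xi=\tau\xi_\g(s)$. If
$\g(s)\in\supp w$, then $\chi(1-\psi)=1$ near this point; otherwise $f$
vanishes near it. Also $J\tr\Psi(kT,0)=kZ$ there. By \eqref{form}, the
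expression \eqref{sp} is
$-i\tau kZ\,w\cdot\xi_\g(s)+\tO(e^{\beta\ell})$. Integration in $s$ and
\eqref{DT} give \eqref{first}.

For \eqref{second} we keep the terms of order zero. In this paragraph
equalities hold up to the error stated there. In particular the viscous
factor equals $1$, and $\p w$ may be replaced by a matrix with range in
$\Pi_s$. Then $a_w=-\p w$, and \eqref{form} gives
\[
f(s,0,0)=-J\tr(B_s^kU(s)).
\]
In the second term of \eqref{sp} only the part $-ih\Psi$ of $b$
matters, where $h=\tau\,w(y)\cdot(\xi_*(Y)+\eta)$. At the origin $h$
and its first derivatives are $\tO(\tau\nu)$, and
$\sum_j\p_{Y_j}\p_{\eta_j}h=\tau\tr(\p w\;\p y/\p Y)$. By \eqref{dY},
the restriction of $\p y/\p Y$ to $\Pi_s$ is $(I-P_s^k)^{-1}$. So the
second term equals
\[
J\,(1+\tr B^k)\tr\big((I-P_s^k)^{-1}U(s)\big).
\]
Adding the two terms and integrating in $s$ we obtain \eqref{second}.
Theorem~\ref{T:trace} is proved.

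\section{Proof of the main theorems}\label{S:proof}

Countable unions of shy sets are shy, so we may fix $\sigma>0$ and
$0<\delta<1/2$. We also fix $M$, and consider only $M$-regular
streamlines with $\beta\geq\sigma+1/M$. Section~\ref{S:trace} will be
applied with $2M$ in place of $M$, which leaves room for small
perturbations. Put $K=(p+3)M$, with $p=0$ in the case of
Theorem~\ref{T:main}. For a large integer $m$ let
\[
\e_0=2^{-m},\qquad \ell=K\log(1/\e_0),\qquad r=2^{-n},\qquad
A=2^{-n^2},
\]
where $n$ is determined by $\ell^{-4}\leq r<2\ell^{-4}$. As
$m\to\infty$, the number $A$ is smaller than every power of $1/\ell$
and larger than every positive power of $\e_0$. The viscosity will
range over $[\e_0,2\e_0]$.

Let $\tau_0=\e_0^{-1/2+\delta/3}$ and
$D=\lceil\e_0^{-\delta/3}\rceil$. In $[\tau_0,2\tau_0]$ we choose at
least $\tau_0/(4D)$ sets $S$, each made of $D$ consecutive integers, at
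mutual distances at least $2D$. We call them bands. Their elements
satisfy (H4) with $\kappa=1/(4K)$, and also
$\e\tau^2\leq8\e_0^{2\delta/3}$. The regions
\[
\Sigma_S=\{\lambda:\ \re\lambda>\sigma,\ \dist(-\im\lambda,S)<D\}
\]
are disjoint. We say that a family of operators, indexed by
$\e\in[\e_0,2\e_0]$, \emph{misses} $S$ if one of its members has no
eigenvalue in $\Sigma_S$. If some member has fewer than
$\e_0^{-1/2+\delta}$ eigenvalues with $\re\lambda>\sigma$, we call the
family \emph{deficient}. For large $m$, a deficient family misses at
least half of the bands.

\begin{lemma}\label{L:upper}
Suppose that $\bL_u^\e$ has no eigenvalue in $\Sigma_S$. Then for
$\tau\in S$,
\[
|G(u,\e,\tau)|\leq C\e_0^{-2}e^{\sigma\ell}
\leq C\e_0^{p+1}e^{\beta\ell}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L:semigroup}, $G=\sum_\lambda F(\lambda)$, where
\[
F(\lambda)=\int\rho(t-t_0)e^{(\lambda+i\tau)t}\,\frac{dt}{t},
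\]
and $\sum_\lambda e^{\re\lambda}\leq C\e_0^{-2}$. If
$\re\lambda\leq\sigma$, then
$|F(\lambda)|\leq Ce^{\sigma\ell}e^{\re\lambda}$. For the other
eigenvalues $\sigma<\re\lambda\leq\Lambda$ and $|\lambda+i\tau|\geq D$.
Integration by parts gives
$|F(\lambda)|\leq C_ND^{-N}e^{\Lambda\ell}\leq e^{\re\lambda}$ for $N$
large. The second inequality follows from the choice of $K$.
\end{proof}

Fix a smooth radial function $\vartheta\geq0$ supported in the unit
ball, with $\vartheta(0)=1$. For $e\in\R^3$ let
$W_e(z)=\frac12\curl(\vartheta(z)\,e\times z)$, and put
\[
w_{n,y,e}(x)=W_e(2^n(x-y)).
\]
On the line $\R e$ we have $W_e=\vartheta e$. Suppose that $\g$ is
$M$-regular and $|y-\g(0)|\leq6r^2$. Then $w=w_{n,y,e}$ satisfies (H3).
For $e=u(\g(0))$, formula \eqref{DT} gives
$D_wT=-r\int\vartheta(se)\,ds+O(r^2)$, so that
\begin{equation}\label{move}
|D_wT|\geq cr .
\end{equation}
By linearity in $e$, the bound \eqref{move} also holds when $e$ is one
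of the three coordinate vectors.

\subsection{Proof of Theorem~\ref{T:main}}

Let $\cE_m$ be the set of $u\in\cX$ that have an $M$-regular streamline
with $\beta\geq\sigma+1/M$, and for which the family $\bL^\e_u$ is
deficient. This set is closed, because $\cN_\sigma$ is lower
semicontinuous. We must show that $\limsup_m\cE_m$ is shy.

Consider the random field
\[
X=\sum_{n\geq1}2^{-n^2}\sum_{y,e}a_{n,y,e}\,w_{n,y,e}.
\]
Here $y$ runs over the grid of step $2\pi4^{-n}$ in $\T^3$, $e$ runs
over the coordinate vectors, and the coefficients are independent and
uniform on $[-1,1]$. The series converges in every $C^j$, uniformly in
the coefficients. So its law has compact support in $\cX$. By the
Borel--Cantelli lemma it is enough to prove that, for each $u_0\in\cX$
and all large $m$,
\begin{equation}\label{prob}
\mathbb P(u_0+X\in\cE_m)\leq\e_0^{\delta/4}.
\end{equation}
We take for $\cB$ the set of all fields $u_0+X$ with coefficients in
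$[-3,3]$.

If $u_0+X\in\cE_m$, then one of the fields $w=w_{n,y,e}$ of generation
$n$ satisfies $|y-\g(0)|\leq6r^2$ and \eqref{move} for a streamline
$\g$ as in the definition of $\cE_m$. There are $\tO(1)$ fields in this
generation. Fix one of them, and condition on all coefficients except
its own. If the corresponding event is not empty, choose a field $u$ in
it. The other possible fields are among
\[
u_a=u+aw,\qquad |a|\leq2A .
\]
We claim that for each band $S$,
\begin{equation}\label{claim}
\operatorname{meas}\{a:\ |a|\leq2A,\ \bL^\e_{u_a}\text{ misses }S\}
\lesssim D^{-1}.
\end{equation}
Averaging over $S$, we then get the same bound for the set of $a$ for
which the family is deficient. So the probability in \eqref{prob} is
$\tO(A^{-1}\e_0^{\delta/3})$, which suffices.

To prove \eqref{claim}, choose $k$ as in (H2) and put $t_0=kT$. The
streamline persists for $|a|\leq2A$. The first two derivatives of $T$,
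$\xi_\g$, $P$ and $B$ with respect to $a$ are $\tO(1)$. Since $A$ is
smaller than every power of $1/\ell$, hypotheses (H1)--(H3) hold for
all $u_a$, with $2M$ in place of $M$. (The ball in (H3) still contains
$\supp w$.) The function $\theta(a)=kT(a)$ satisfies $|\theta'|\geq cr$
by \eqref{move}, and its range has length less than $2\pi$. Also
$\p_aZ=\tO(e^{\beta\ell})$. Thus \eqref{first} says that
\[
\p_a\big(G-Ze^{i\tau\theta}\big)=\tO(e^{\beta\ell}).
\]
Let $Z_0$ be the value of $Z$ at $a=0$, $\e=0$. Then
$|Z_0|\geq ce^{\beta\ell}/\ell$ and $Z=Z_0(1+o(1))$. Integrating in $a$
we obtain
\begin{equation}\label{diff}
G(u_a,\e,\tau)=G(u,\e,\tau)
+Z_0\big(e^{i\tau\theta(a)}-e^{i\tau\theta(0)}+o(1)\big)
\end{equation}
as $m\to\infty$, uniformly in $a$, $\e$ and $\tau\in S$.

We read \eqref{diff} as an identity in $\C^S$, with the norm
$\|v\|^2=D^{-1}\sum_\tau|v_\tau|^2$. Let
$\mathbf e(\theta)=(e^{i\tau\theta})_{\tau\in S}$, a unit vector. By
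Lemma~\ref{L:semigroup}, the vector $G(u,\e,\cdot)$ is holomorphic and
bounded by $\e_0^{-C}$ on the disc $|\e-\frac32\e_0|\leq\e_0$. On
$[\e_0,2\e_0]$ it therefore differs by at most $1$ from its Taylor
polynomial of some degree $d\leq C\ell$. Let $V$ be the span of the
coefficients of this polynomial and of $\mathbf e(\theta(0))$. Then
$\dim V\leq d+2$, and $V$ depends neither on $a$ nor on $\e$.

If $\bL^\e_{u_a}$ misses $S$, then for some $\e$ the left hand side of
\eqref{diff} is $o(|Z_0|)$, by Lemma~\ref{L:upper}. Hence
$\mathbf e(\theta(a))$ is at distance $o(1)$ from $V$. Its orthogonal
projection onto $V$ then satisfies
$\|\pi_V\mathbf e(\theta(a))\|^2\geq1/2$. On the other hand, Parseval's
identity, applied to an orthonormal basis of $V$, gives
\[
\int_0^{2\pi}\|\pi_V\mathbf e(\theta)\|^2d\theta=\frac{2\pi\dim V}{D}.
\]
So these values $\theta(a)$ fill a set of measure at most $C\ell/D$.
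Since $|\theta'|\geq cr$, this proves \eqref{claim} and the theorem.
\qed

\subsection{Proof of Theorem~\ref{T:given}}

Now the perturbation is too small to make the phase $\tau kT$ turn. We
use two parameters instead, one to change the period and one to change
the amplitude.

It is enough to treat one active streamline $\g$ of $u$, which we take
to be $M$-regular with $\beta\geq\sigma+1/M$. Choose smooth periodic
families $U_j(s)$, $j=1,2,3$, of traceless maps of $\Pi_s$, which at
$s=0$ form a basis of the traceless maps. Let $\Xi_j$ be the potentials
given by Lemma~\ref{L:jet}. Define
\[
v_{n,0}=w_{n,\g(0),u(\g(0))},\qquad
v_{n,j}=\curl\big(\vartheta(2^n(x-\g(0)))\,\Xi_j\big).
\]
These fields satisfy (H3). For $j\geq1$ we have $v_{n,j}=0$ and
$\p v_{n,j}=\vartheta U_j$ on $\g$. Put
\[
X=\sum_{n\geq1}2^{-n^2}\sum_{j=0}^3a_{n,j}\,v_{n,j},
\]
with independent coefficients, uniform on $[-1,1]$. The set of $w$ for
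which the family $\bL^\e_{u+\e^pw}$ is deficient is closed. As before,
it suffices to show the following. For each $w_0\in\cX$, each band $S$
and all large $m$, the family with $w=w_0+X$ misses $S$ with
probability at most $\e_0^c$, where $c>0$ does not depend on $m$ or
$S$.

Choose $k$ for $\g$ as in (H2), put $t_0=kT$, and fix one $\tau\in S$.
Let $\pi_+$ be the spectral projection of $B$ onto its expanding
direction. Then
\[
R_0/\tr B^k=(I-P^k)^{-1}-\pi_++o(1).
\]
Both matrices on the right are bounded. The traceless part of the first
has nonnegative determinant, since its eigenvalues are imaginary or
zero. The traceless part of $\pi_+$ has determinant $-1/4$. So the two
traceless parts stay a fixed distance apart, and
$|\tr(R_0U_j(0))|\geq ce^{\beta\ell}$ for some $j\in\{1,2,3\}$. For the
field $v_{n,j}$ the integral in \eqref{second} is therefore real and of
modulus at least $cre^{\beta\ell}$.

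We condition on all coefficients except $a=Aa_{n,0}$ and $a'=Aa_{n,j}$.
Write $G(a,a',\e)$ for $G(u+\e^pw,\e,\tau)$. The streamline of
$u+\e^pw$, its period, its covector and its period maps differ from
those of $u$ by $O(\e_0)$. So $\nu\lesssim\e_0$ for the field
$v_{n,j}$. The numbers $\tau^{-1}$, $\tau\e_0$ and $\e_0\tau^2$ are
bounded by a positive power of $\e_0$. Let
$\mathcal G=\e^{-p}e^{-i\tau kT-\beta\ell}G$, where $T$ and $\beta$
refer to $u$. Formulas \eqref{first}, \eqref{second} and \eqref{move}
give
\[
\p_a\mathcal G=\tau\big(ic_0+O(\e_0^c)\big),\qquad
\p_{a'}\mathcal G=c_1+O(\e_0^c).
\]
Here $c_0$ and $c_1$ are real and independent of $a,a',\e$, and their
moduli lie between $\ell^{-C}$ and $\ell^C$.

Divide the range $[-A,A]$ of $a$ into $\tau$ equal intervals, and
condition on $a$ lying in one of them, with left end $a_*$. Then
\[
\mathcal G(a,a',\e)=\mathcal G(a_*,0,\e)+z+O(A\e_0^c),\qquad
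z=ic_0\tau(a-a_*)+c_1a' .
\]
The point $z$ is uniformly distributed in a rectangle in $\C$ whose
sides lie between $A\ell^{-C}$ and $A\ell^C$. By
Lemma~\ref{L:semigroup}, $\mathcal G(a_*,0,\e)$ is holomorphic and
bounded by $\e_0^{-C}$ on the disc $|\e-\frac32\e_0|\leq\e_0$. So on
$[\e_0,2\e_0]$ it is within $\e_0$ of a polynomial $h$ of degree
$d\leq C\ell$. If the family misses $S$, then
$|\mathcal G(a,a',\e)|\leq C\e_0$ for some $\e$, by
Lemma~\ref{L:upper}. Taking $c<1$, we see that $z$ then lies within
$CA\e_0^c$ of the curve $-h([\e_0,2\e_0])$.

This curve consists of at most $2d$ arcs on which both coordinates are
monotone. Such an arc meets a square in a connected piece whose length
is at most twice the side of the square. Hence the points $z$ in
question fill an area $\tO(A^2\e_0^c)$, and their probability is
$\tO(\e_0^c)$. This proves the theorem. \qed

\section{Density of active streamlines}\label{S:dense}

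In this section we prove Theorem~\ref{T:dense}. We combine two devices
from dynamics: changing the derivative along a closed orbit, as in
Franks' lemma \cite{Fr}, and creating an open set of closed orbits near
an elliptic one, as in \cite{GT}. The new point is that $P$ and $B$
have to be controlled separately.

A \emph{framed streamline} is a closed streamline, not necessarily
elliptic, together with a periodic solution $\xi$ of the second
equation in \eqref{BAS} such that $u\cdot\xi=1$. The planes $\Pi_t$ and
the maps $P,B$ are defined as before. Choose an orthonormal frame of
$\Pi_t$, $0\leq t\leq T$, whose derivatives are parallel to $\xi$. Let
$H(t)$ be the matrix of $\p u$, restricted and projected to $\Pi_t$. In
this frame the linearized flow and the amplitude equation become
\begin{equation}\label{pm}
\dot y=Hy,\qquad \dot b=-Hb .
\end{equation}
Let $Y_\pm(t)$ be their fundamental matrices.

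Let $U(t)$ be a smooth traceless matrix function with compact support
in $(0,T)$, and let $V_U$ be the field given by Lemma~\ref{L:jet}.
Adding $V_U$ to $u$ keeps the framed streamline and replaces $H$ by
$H+U$. To first order,
\begin{equation}\label{var}
P^{-1}\delta P=\int_0^TY_+^{-1}UY_+\,dt,\qquad
B^{-1}\delta B=-\int_0^TY_-^{-1}UY_-\,dt .
\end{equation}
We call the streamline \emph{flexible} if the traceless parts of the
matrices $H(t)$ are not all multiples of one matrix.

\begin{lemma}\label{L:flex}
For a flexible streamline the map \eqref{var} is onto
$\mathfrak{sl}_2\times\mathfrak{sl}_2$. If in addition
$|\tr P|\leq2\leq|\tr B|$, then $u$ is in the $C^\infty$-closure of
$\cU$.
\end{lemma}

\begin{proof}
If the map is not onto, there are traceless matrices $m_\pm$, not both
zero, such that $Y_+m_+Y_+^{-1}=Y_-m_-Y_-^{-1}$ for all $t$. This
common value $m(t)\neq0$ satisfies $\dot m=[H,m]=-[H,m]$. So $m$ is
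constant and commutes with every $H(t)$. The traceless parts of the
$H(t)$ are then multiples of $m$, a contradiction. By the implicit
function theorem, small $U$ from a six-dimensional space realize all
pairs near $(P,B)$. Among them are pairs with $|\tr P|<2<|\tr B|$.
\end{proof}

A variation with $\delta P=0$ can be realized to first order without
changing the dynamics at all. Put
\[
W(t)=Y_+(t)\Big(\int_0^tY_+^{-1}UY_+\,ds\Big)Y_+(t)^{-1}.
\]
This function is traceless, has compact support in $(0,T)$, and
satisfies $\dot W+[W,H]=U$. Let $\Phi_\lambda$ be the flow of $V_W$.
The field $(\Phi_\lambda)_*u\in\cX$ has the same framed streamline, and
$Y_+$ is replaced by $e^{\lambda W}Y_+$. Therefore
\begin{equation}\label{conj}
P\text{ is unchanged and }H\text{ becomes }H+\lambda U+O(\lambda^2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:dense}]
\emph{Step 1.} We reduce (i) to the case where, in some region,
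\begin{equation}\label{tori}
u=\Omega_1(I)\p_{\theta_1}+\Omega_2(I)\p_{\theta_2}\neq0,\qquad
\theta_1,\theta_2\in\R/\Z,
\end{equation}
and the volume is $dI\,d\theta_1d\theta_2$. If $u$ is a steady Euler
flow with nonconstant Bernoulli function, this function has a regular
level by Sard's theorem. Near a component of this level $u$ and
$\curl u$ commute and are independent. By Arnold's theorem
\cite[Ch.~II]{AK} both are linear in common angle coordinates on a
family of tori. The volume is invariant under both, which gives
\eqref{tori}.

Now let $\g$ be elliptic. By the first formula in \eqref{var} we may
assume that $P$ is conjugate to an irrational rotation. A Floquet frame
gives coordinates $(z,\theta)\in\R^2\times\R/T\Z$ near $\g$ with volume
density $1+O(|z|)$. We make the density equal to $1$ by replacing $z_1$
with the integral of the density in $z_1$. Say that a field has weight
$j$ if its $\theta$-component and its $z$-component are homogeneous
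polynomials in $z$ of degrees $j$ and $j+1$. The part of $u$ of weight
zero is $u^0=\p_\theta+\omega\p_\phi$, where $\phi=\arg z$ and
$\omega T/2\pi$ is irrational. The part of each weight is
divergence-free.

The torus of translations in $(\theta,\phi)$ acts on the
divergence-free fields of weight $j$. On the Fourier component
$(n_1,n_2)$, where $|n_2|\leq j+2$, the operator $[u^0,\cdot\,]$ is
multiplication by $i(2\pi n_1/T+\omega n_2)$. These numbers are bounded
away from zero unless $n_1=n_2=0$. So time-one maps of divergence-free
fields of weights $1,\dots,N$ successively remove the non-invariant
terms. We obtain the Birkhoff normal form
\[
u=f_1(|z|^2)\p_\theta+f_2(|z|^2)\p_\phi+O(|z|^N).
\]
By the homotopy formula, the remainder has a vector potential of size
$O(|z|^{N+1})$. Cutting off this potential at radius $\varrho$ removes
the remainder near $\g$, at a cost $O(\varrho^{N-j})$ in $C^j$. As $N$
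and $\varrho$ are arbitrary, $u$ is a $C^\infty$-limit of fields of the
form \eqref{tori}.

\emph{Step 2.} We add to $\Omega$ a small compactly supported function
of $I$, translate $I$, and change the angles by a unimodular matrix.
This lets us assume that $\Omega_1(0)=0$, $\Omega_1'(0)\neq0$ and
$\Omega_2(0)=f>0$. Define a local coordinate $y_2(I)$ by
$\int_0^I\Omega_1=\pm y_2^2/2$, and write $\Omega_2=f+y_2h(y_2)$. Put
$y_1=\pm\theta_1/y_2'(I)$ and $\theta=\theta_2-y_1h(y_2)$. These
coordinates preserve volume, and near the circle $\g=\{y=0\}$ we have
\[
u=y_2\p_{y_1}+f\p_\theta .
\]
The covector $d\theta/f$ frames $\g$, and $\tr P=2$. The condition
$\delta P=0$ does not restrict the values of $U$ at two given times. So
by \eqref{conj} a small conjugation makes $\g$ flexible. If now
$|\tr B|\geq2$, we are done by Lemma~\ref{L:flex}.

\emph{Step 3.} Suppose that $|\tr B|<2$. By Lemma~\ref{L:flex} there is
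$U$ with $\delta P=0$ and $\delta\tr B\neq0$. Let $\Phi_\lambda$,
$0\leq\lambda\leq\lambda_0$, be the corresponding conjugations, with
$\lambda_0$ as small as we like. Fix a field $V\in\cX$ equal to
$y_1\p_{y_2}$ near $\g$; it is obtained by cutting off a stream
function. For a large integer $q$ put
\[
u^q=u-(2\pi f/q)^2V,\qquad u^q_\lambda=(\Phi_\lambda)_*u^q .
\]
Near $\g$ the $y$-motion under $u^q$ is a harmonic oscillation of
period $q/f$. So every streamline $\g'\neq\g$ of $u^q$ that is close
enough to $\g$ is closed. It follows $\g$ exactly $q$ times, is framed
by $d\theta/f$, and has $P=I$.

Let $B(\lambda)$ be the amplitude period map of $\g$ for $u^q_\lambda$.
For large $q$ it is conjugate to a rotation, and as $\lambda$ varies
the angle sweeps an interval independent of $q$. The set $\{|\tr|<2\}$
in $SL(2,\R)$ has two components, distinguished by the sense of
rotation. For large $q$, the path $B(\lambda)^q$ visits both. Now take
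$\g'$ very close to $\g$. The streamline $\Phi_\lambda(\g')$ of
$u^q_\lambda$ is flexible and has $P=I$. Its amplitude period map is
continuous in $\lambda$ and uniformly close to $B(\lambda)^q$. So it
also visits both components, and has $|\tr|\geq2$ for some $\lambda$.
By Lemma~\ref{L:flex} this $u^q_\lambda$ is in the closure of $\cU$.
Since it is arbitrarily close to $u$, we have proved (i).

\emph{Step 4.} An elliptic streamline, together with $\xi_\g$, $P$ and
$B$, depends continuously on $u$ in the $C^1$ topology. So $\cU$ is
$C^1$-open. By \cite[Corollary~1.4]{AB}, a $C^1$-generic
divergence-free field on a closed three-manifold is either Anosov or
has a dense set of elliptic closed orbits. There are no Anosov flows on
$\T^3$, since in dimension three they force exponential growth of the
fundamental group \cite{PT}. After mollification we find that smooth
fields with an elliptic closed streamline are $C^1$-dense. Now (ii)
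follows from (i).
\end{proof}

\subsection{Discussion}

The set $\cU$ contains steady Euler flows. For an explicit one, let
\begin{align*}
h&=\tfrac{2}{25}(\cos5x_2-\cos5x_1)+\tfrac i6\sin3x_1\sin4x_2,\\
g&=\tfrac1{338}(\cos13x_1+\cos13x_2)
+\tfrac1{50}\re\big(he^{12ix_3}\big),\\
u&=13\curl(ge_3)+\curl\curl(ge_3).
\end{align*}
Since $\Delta g=-169g$, we have $\curl u=13u$. With $z=x_1+ix_2$ we
have $h=z^2+O(|z|^4)$, and
\[
u_1+iu_2=\tfrac{13i}2z-ie^{-12ix_3}\bar z+O(|z|^3),\qquad
u_3=1+O(|z|^2).
\]
So the $x_3$-axis is a closed streamline of period $2\pi$, framed by
$e_3$. After we factor out $e^{-6it}$, equations \eqref{pm} become
\[
\dot y=\tfrac{25i}2y-i\bar y,\qquad \dot b=-\tfrac i2b+i\bar b .
\]
The eigenvalues of $P$ are $\exp(\pm i\pi\sqrt{621})$, which are not
real, and $\beta(\g)=\sqrt3/2$. Theorem~\ref{T:given} applies to this
Beltrami flow and to all Beltrami flows near it.

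The eigenvalues found above have imaginary parts of order
$\e^{-1/2+\delta/3}$. They do not converge to Euler eigenvalues, in
contrast with those of \cite{SF}. For each fixed $\e$, an unstable
eigenvalue implies nonlinear instability of the equilibrium in $L^2$
\cite{FPS}. So the equilibria in Theorems~\ref{T:main} and
\ref{T:given}, for $u\in\cU$, are nonlinearly unstable at all small
viscosities.

We do not know whether the exceptional sets in these theorems are
empty. In particular, we have not shown that one may take $w=0$ in
Theorem~\ref{T:given}. Nor do we claim that $\cU$ is $C^\infty$-dense
in all of $\cX$. Hyperbolic streamlines are not covered, since
Lemma~\ref{L:flow} fails for them.

\section{Appendix}

We first record the properties of the viscous semigroup used above.

\begin{lemma}\label{L:semigroup}
Let $u$ and $w$ range in a bounded subset of $\cX$, where $w=0$ is
allowed. Let $p\geq1$ be an integer and $0<\e_0\leq1$. For complex $\e$
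with $|\e-\frac32\e_0|\leq\e_0$ put
$\bL=\bL^0_u+\e^p\bL^0_w+\e\Delta$. Then for $t\geq1$ the operator
$e^{t\bL}$ has a smooth kernel, its trace norm is at most
$C\e_0^{-2}e^{Ct}$, and its trace is holomorphic in $\e$. Moreover, for
$v\in\cX$,
\[
\Tr e^{t\bL}=\sum_\lambda e^{t\lambda},\qquad
\sum_\lambda e^{\re\lambda}\leq C\e_0^{-2},\qquad
D_v\Tr e^{t\bL}=t\Tr(e^{t\bL}\bL^0_v),
\]
where the eigenvalues of $\bL$ are repeated according to multiplicity.
\end{lemma}

\begin{proof}
The operator $\bL$ is a first order perturbation of $\e\Delta$, and
$\re\e\geq\e_0/2$. So it generates an analytic smoothing semigroup on
every Sobolev space, depending holomorphically on $\e$. Let
$y_j(t)=\|(1-\Delta)^{j/2}e^{t\bL}f\|_{L^2}^2$. The field $u$ is real
and divergence-free, and $\bQ$ commutes with derivatives. The term with
$\e^p\bL_w^0$ is absorbed by half of the dissipation. Hence the energy
inequality gives
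\[
\dot y_j\leq C_jy_j-\tfrac12\e_0\,y_{j+1}.
\]
The sum $\sum_{j=0}^4(\e_0t/2)^jy_j/j!$ therefore grows at most like
$e^{Ct}$. It follows that $\|e^{t\bL}\|\leq e^{Ct}$ and
$\|e^{\bL}\|_{L^2\to H^4}\leq C\e_0^{-2}$. The embedding of $H^4(\T^3)$
into $L^2$ is of trace class, which gives the trace norm bound. The
first two displayed statements are Lidskii's theorem and Weyl's
inequality \cite{S}. The third follows from Duhamel's formula and the
cyclicity of the trace.
\end{proof}

The second lemma produces fields with a prescribed derivative along a
streamline.

\begin{lemma}\label{L:jet}
Let $\g$ be a framed streamline. Let $U(t)$ be a smooth periodic family
of traceless maps of $\Pi_t$, extended to $\R^3$ by $Uu=0$. There is a
smooth field $\Xi$, depending linearly on $U$ and vanishing to second
order on $\g$, such that $V_U=\curl\Xi$ satisfies $V_U=0$ and
$\p V_U=U$ on $\g$. In particular $\p V_U^\top\xi=0$ on $\g$.
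\end{lemma}

\begin{proof}
Let $e$ be the unit tangent, and let $z\perp e$ be the displacement
from the nearest point of $\g$. Since $Ue=0$ and $\tr U=0$, we can
write $Uz=\nabla_zh\times e+l(z)e$, where $h$ is a quadratic form and
$l$ is a linear form on $e^\perp$. The field
$\Xi=h(z)e+\frac13l(z)\,e\times z$ has $\curl\Xi=Uz+O(|z|^2)$. It
remains to multiply $\Xi$ by a cutoff equal to $1$ near $\g$.
\end{proof}

\end{document}
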